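# Boundary regularity and Young's law for minimizers of the fractional capillarity energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maggi and Valdinoci derived a nonlocal Young's law at contact points where the droplet is *assumed* to be regular. We prove regularity at the wall for minimizers. In a $C^{1,\alpha}$ container, $\alpha<s$, the interface is $C^{1,\alpha}$ up to the wall and satisfies Young's law at all contact points outside a closed set of dimension at most $n-3$. This set is empty if $n=2$. For $s$ close to $1$ we classify the minimizing cones in dimensions $n\le4$, and the exceptional set is then empty in these dimensions.

## 1. Introduction

### Setting

Let $n\ge2$, $s\in(0,1)$, $\sigma\in(-1,1)$, and
$$K(x)=|x|^{-n-s},\qquad I(A,B)=\int_A\int_BK(x-y)\,dy\,dx,\qquad P(A)=I(A,A^c).$$
Let $\Omega\subset\mathbb R^n$ be open with $C^1$ boundary. For $E\subset\Omega$ write $E'=\Omega\setminus E$. The fractional capillarity energy of [MV] is $I(E,E')+\sigma I(E,\Omega^c)$. Its localization to a ball $B$ is
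$$\mathcal E(E;B)=I(E\cap B,E')+I(E\setminus B,E'\cap B)+\sigma I(E\cap B,\Omega^c).$$
We call $E$ a *$\Lambda$-minimizer in $B$* if
$$\mathcal E(E;B)\le\mathcal E(F;B)+\Lambda|E\Delta F|\qquad\text{for all }F\subset\Omega\text{ with }E\Delta F\subset B.$$
It is an *almost minimizer* in an open set $U$ if this holds, for some $\Lambda$, in a ball around each point of $U$. A *global minimizer* in $H=\{x_n>0\}$ is a $0$-minimizer in every ball, with $\Omega=H$.

Changing $K$ by an integrable function only changes $\Lambda$. So our class contains the almost minimizers of [MV] for all truncated kernels $K1_{B_\varepsilon}$. By [MV, §5], it contains the volume-constrained minimizers with a bounded potential.

Let $\operatorname{spt}E$ be the support of $1_E\,dx$. The *interface* is $M=\operatorname{spt}E\cap\operatorname{spt}E'$, which is $\overline{\Omega\cap\partial E}$ in the notation of [MV]. The *contact set* is $\Gamma=M\cap\partial\Omega\cap U$. A *blow-up* at $x$ is an $L^1_{\rm loc}$ limit of $(E-x)/r_j$ with $r_j\to0$.

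Define $\theta=\theta(s,\sigma)\in(0,\pi)$ by
$$\int_0^\theta\sin^sa\,da=\frac{1+\sigma}2\int_0^\pi\sin^sa\,da .$$
This is the Young angle of [MV]; see (3) below. A *Young wedge* in the half-space $\{x\cdot e>0\}$ is a set $\{x\cdot e>0,\ x\cdot\nu<0\}$, where $e,\nu$ are unit vectors and $\nu\cdot e=\cos\theta$.

### Previous results

The main theorem of [MV] (Theorem 1.4) gives Young's law
$$\nu_E\cdot\nu_\Omega=\cos(\pi-\theta)\tag{1}$$
at contact points near which $M$ is assumed to be a $C^{1,\alpha}$ manifold with boundary, with $\alpha>s$. That paper also proves density estimates up to the wall.

Inside $\Omega$, the interface is regular outside a set of dimension at most $n-3$, and at most $n-8$ for $s$ close to $1$ [CRS, CG, SV, CV, MV]. This theory does not reach the wall, because the wall term scales like the perimeter itself.

Dipierro, Maggi and Valdinoci [DMV] proved a boundary monotonicity formula and classified the planar minimizing cones. They listed three open problems: regularity of minimizers up to the wall, a boundary regularity criterion, and rigidity of cones in higher dimensions. The survey [V] also records that a complete boundary theory is missing. I know of no later result on these problems, even for regularity in the plane. For the classical energy, see [T, DPM, CEL].

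### New results

**Theorem A (boundary regularity).** Let $E$ be an almost minimizer in $U$. There is a relatively closed set $\Sigma\subset\Gamma$ such that:

1. Every blow-up at every point of $\Gamma\setminus\Sigma$ is a Young wedge.
2. If $\partial\Omega$ is $C^{1,\alpha}$ with $0<\alpha<s$, then near each point of $\Gamma\setminus\Sigma$ the set $M$ is a $C^{1,\alpha}$ hypersurface with boundary $\Gamma$, and (1) holds.
3. $\Sigma=\emptyset$ if $n=2$, and $\dim_{\mathcal H}\Sigma\le n-3$ if $n\ge3$.

**Theorem B ($s$ close to 1).** There is an absolute constant $\sigma_0>0$ with the following property. Put $N=7$ if $|\sigma|<\sigma_0$ and $N=4$ otherwise. There is $s_*(\sigma)<1$ such that for $s\in(s_*,1)$:

1. If $n\le N$, every minimizing cone in $H$ is $\emptyset$, $H$, or a Young wedge.
2. In Theorem A, $\Sigma=\emptyset$ if $n\le N$, and $\dim_{\mathcal H}\Sigma\le n-N-1$ if $n>N$.

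Combined with the interior theory, this shows that minimizing droplets in smooth containers have no singular points in $\mathbb R^2$ for every $s$, and in $\mathbb R^3$ and $\mathbb R^4$ for $s$ close to $1$. Both theorems rest on the following criterion.

**Theorem C ($\varepsilon$-regularity).** For $0<\alpha<s$ there is $\varepsilon_0(n,s,\sigma,\alpha)>0$ with the following property. Let $\Omega=\{x_n>f(x')\}$ with $f\in C^1(\mathbb R^{n-1})$, $f(0)=0$ and $|\nabla f|\le\varepsilon_0$. Let $E$ be an $\varepsilon_0$-minimizer in $B_1$ with $|(E\Delta W)\cap B_1|\le\varepsilon_0$ for a Young wedge $W$ in $H$.

Then all blow-ups at contact points in $B_{1/2}$ are Young wedges. If $f\in C^{1,\alpha}$, then $M\cap B_{1/2}$ is a $C^{1,\alpha}$ hypersurface with boundary $M\cap\partial\Omega\cap B_{1/2}$, along which (1) holds.

We obtain (1) directly, so the exponent $\alpha>s$ assumed in [MV] is neither needed nor claimed. We do not treat the anisotropic kernels or the non-minimizing critical points also allowed there.

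### Method

We improve flatness by compactness, following the scheme of [CRS]. The main tool is inequality (11), which holds up to the wall. It adapts the calibrations of Cabré [C] and Pagliari [P]. It yields both compactness and the linearized problem, which is the Neumann problem for the *regional* fractional Laplacian of order $1+s$. The idea of classifying cones through estimates uniform as $s\to1$ comes from [CV].

## 2. Preliminaries

We use the following published results.

**(F1)** For bounded $Z\subset H$, $I(Z,H^c)\le I(Z,H\setminus Z)$ [MV, §6]. For every bounded $Z$, $(1-s)P(Z)\ge c(n)|Z|^{1-s/n}$ [FS].

**(F2)** Blow-ups of a global minimizer in $H$ at points of $\partial H$ are cones. For $n=2$, the minimizing cones other than $\emptyset$ and $H$ are Young wedges [DMV, Theorem 1.2, Corollary 1.3 and its proof, Theorem 1.4].

**(F3)** Let $G$ be $\mathbb R^m$ or a half-space in $\mathbb R^m$. Write $[v]=v(\xi)-v(\eta)$ and
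$$\mathcal B(v,w)=\frac12\iint_{G\times G}\frac{[v][w]}{|\xi-\eta|^{m+1+s}}\,d\xi\,d\eta .$$
Suppose $u\in H^{(1+s)/2}_{\rm loc}(\overline G)$, $|u|\le C(1+|\xi|)^{1+\alpha}$ with $\alpha<s$, and $\mathcal B(u,\zeta)=0$ for all $\zeta\in C_c^\infty(\mathbb R^m)$. Then $u$ is affine. In the half-space case it is independent of the normal variable. See [Fa1] and [Fa2, Theorem 4.1].

Two further results, used only for Theorem B, are stated in §6.

The set $E$ is a $\Lambda$-minimizer for $\sigma$ if and only if $E'$ is one for $-\sigma$, and $\theta(s,-\sigma)=\pi-\theta(s,\sigma)$. The phrase "by symmetry" refers to this.

Fix $\ell_0=\ell_0(n,\sigma)>0$ with
$$|\sigma|(1+\ell_0)^{2n+2}<1,\qquad 4\ell_0\le\min_{0\le s\le1}\sin\theta(s,\sigma).$$
A *graph domain* is a set $\Omega=\{x_n>f(x')\}$ with $f\in C^1(\mathbb R^{n-1})$ and $|\nabla f|\le\ell_0$. We write $d(x)=x_n-f(x')$.

Changing $E$ and $\Omega$ outside $B_{2r}(x)$ preserves $\Lambda$-minimality in $B_r(x)$, with a larger $\Lambda$. So near any contact point we may assume that $\Omega$ is a graph domain with $\sup|\nabla f|$ as small as we wish.

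The next two lemmas are essentially in [MV]. We include proofs because we need constants that are uniform as $s\to1$.

**Lemma 1.** Let $\Omega$ be a graph domain and $E$ a $\Lambda$-minimizer in $B_r(x)$ with $\Lambda r^s\le c$. Then $(1-s)P(E\cap B_r(x))\le Cr^{n-s}$. If $x\in\operatorname{spt}E$, then $|E\cap B_r(x)|\ge cr^n$. The same holds for $E'$. The constants depend only on $n$, $\sigma$ and a lower bound for $s$.

*Proof.* Let $Z=E\cap B_\rho(x)$ with $\rho\le r$, and $V(\rho)=|Z|$. Comparison with $E\setminus Z$ gives
$$I(Z,\Omega\setminus Z)+\sigma I(Z,\Omega^c)\le2I(Z,B_\rho(x)^c)+\Lambda|Z|.$$
Applying (F1) after the shear $(x',x_n)\mapsto(x',d(x))$ gives $I(Z,\Omega^c)\le(1+\ell_0)^{2n+2}I(Z,\Omega\setminus Z)$. So the left side is at least $cP(Z)$. The isoperimetric inequality absorbs $\Lambda|Z|$, and we get
$$cV(\rho)^{1-s/n}\le(1-s)P(Z)\le C(1-s)\int_Z(\rho-|y-x|)^{-s}dy .$$
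This proves the first claim.

Integrating in $\rho$ gives $V(\rho/2)^{1-s/n}\le C\rho^{-s}V(\rho)$. Hence, if $\rho^{-n}V(\rho)$ is small enough for one $\rho$, it tends to zero along $2^{-j}\rho$. If $r^{-n}|E\cap B_r(x)|$ is small, this applies at every centre in $B_{r/2}(x)$. Then $|E\cap B_{r/2}(x)|=0$. ∎

**Lemma 2.** Fix $s$. Let $E_k$ be $\Lambda_k$-minimizers in $B_{R_k}$ in graph domains $\Omega_k$, where $\Lambda_k\to0$, $R_k\to\infty$ and $f_k\to0$ locally uniformly. A subsequence converges in $L^1_{\rm loc}$ to a global minimizer $E$ in $H$. Limits of interface points of $E_k$ are interface points of $E$.

*Proof.* Compactness and the last claim follow from Lemma 1. Given a competitor $F$ for $E$ of finite energy in $B$, compare $E_k$ with $F_k=(F\cap\Omega_k\cap B)\cup(E_k\setminus B)$.

Interactions across $\partial B$ converge by dominated convergence. The wall terms converge because the functions $\operatorname{dist}(\cdot,\partial\Omega_k)^{-s}$ are equi-integrable in $B$. The interaction inside $B$ is lower semicontinuous along $E_k$, and converges along $F_k$ by dominated convergence. ∎

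For $p\ne0$ making an angle $\vartheta$ with $e_n$, put
$$Y(p)=\int_{\{y_n>1\}}\big(\operatorname{sgn}(p\cdot y)+\sigma\big)K(y)\,dy .$$
By oddness and scaling, for $x\in H$,
$$\text{p.v.}\int_H\operatorname{sgn}(p\cdot(y-x))K(x-y)\,dy+\sigma\int_{H^c}K(x-y)\,dy=x_n^{-s}Y(p).\tag2$$
Integrating out $n-2$ variables and using polar coordinates gives
$$Y(p)=\mu\Big((1+\sigma)\int_0^\pi\sin^sa\,da-2\int_0^\vartheta\sin^sa\,da\Big),\qquad \mu=\frac1s\int_{\mathbb R^{n-2}}\frac{dw}{(1+|w|^2)^{(n+s)/2}},\tag3$$
with $\mu=1/s$ if $n=2$. Thus $Y(p)=0$ exactly when $\vartheta=\theta$. The vanishing of (2) is the equation that defines the Young angle in [MV].

## 3. Improvement of flatness

Let $\Omega$ be a graph domain, let $0\in M$, and put $d_0=-f(0)\ge0$. Call a unit vector $\nu$ *admissible at scale $r$* if $r<d_0$ or $\nu\cdot e_n=\cos\theta$. Let $\beta(r)\in[0,1]$ be the least $b$ such that, for some admissible $\nu$,
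$$(E\Delta\{x\cdot\nu<0\})\cap\Omega\cap B_r\subset\{|x\cdot\nu|\le br\}\quad\text{up to a null set.}\tag4$$

If $\nu$ is admissible, then $\Omega\cap B_r$ contains a ball of radius $cr$ centred on $\nu^\perp$, by the choice of $\ell_0$. Suppose (4) holds, and that in this ball $E$ also agrees with a half-space of outer normal $\nu'$ outside a slab of width $b'r$. Comparing the two half-spaces in the ball gives
$$|\nu-\nu'|\le C(b+b').\tag5$$

**Proposition 3.** (a) For $0<\alpha<s$ there is $\delta(n,s,\sigma,\alpha)\in(0,1)$ with the following property. Suppose that $0<\varepsilon\le\delta$, that $E$ is a $\delta\varepsilon$-minimizer in $B_{1/\delta}$ with $0\in M$, and that
$$|\nabla f(x')|\le\delta\varepsilon(1+|x'|)^\alpha\ \text{ for all }x',\qquad\beta(2^j)\le\varepsilon2^{j\alpha}\ \text{ for all integers }j\ge0 .$$
Then $\beta(1/2)\le\varepsilon/2$.

(b) There is $\delta(n,\sigma)>0$ such that the same holds, with $\alpha=1/4$, for all $s\in(1-\delta,1)$ and all global minimizers in $H$.

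The proof occupies the rest of this section. Take counterexamples with $\delta_k\to0$. We drop the index $k$, and $o(\cdot)$ refers to $k\to\infty$. Constants are independent of $k$. After passing to a subsequence, we are in one of three cases:

- **(I)** $s$ is fixed and $d_0\to d_\infty<\infty$.
- **(II)** $s$ is fixed and $d_0\to\infty$.
- **(III)** $s\to1$, $f=0$ and $\Lambda=0$. Here we put $d_\infty=0$.

### Step 1. Limit profiles

By (5), optimal normals at scales $2^j$ and $2^{j+1}$ differ by at most $C\varepsilon2^{j\alpha}$. In cases (I) and (III), let $\nu$ be an optimal normal at a fixed scale $2^{j_0}\ge\sup_kd_0$, with $j_0\ge0$. Then $\nu\cdot e_n=\cos\theta$. In case (II), let $\nu$ be optimal at scale $1$. Comparing it with the normal at the first dyadic scale above $d_0$ gives $|Y(\nu)|\le C\varepsilon d_0^\alpha$.

Use orthonormal coordinates $x=(\xi,z)$ with $z=x\cdot\nu$ and $\xi\in\mathbb R^m$, $m=n-1$. We write $D_r$ for balls in $\mathbb R^m$.

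In cases (I) and (III), arrange that $x_n=\xi_m\sin\theta+z\cos\theta$. Put $t=\xi_m+d_\infty/\sin\theta$ and $G=\{t>0\}$. Then $d=t\sin\theta+o(1)$ when $\xi$ and $z/\varepsilon$ are bounded. In case (II), put $G=\mathbb R^m$.

The hypotheses give, up to null sets,
$$(E\Delta\{z<0\})\cap\Omega\subset\mathcal Z:=\{|z|\le C\varepsilon(1+|x|)^{1+\alpha}\}.\tag6$$
For any fixed constant $C$ in the definition of $\mathcal Z$,
$$\int_{\mathcal Z\setminus B_R}K\le C'\varepsilon R^{\alpha-s}\qquad(R\ge1).\tag7$$

Apply the map $(\xi,z)\mapsto(\xi,z/\varepsilon)$ to $\operatorname{spt}E$ and $\operatorname{spt}E'$. Along a subsequence, the images converge in the Kuratowski sense to closed sets $\mathcal F$ and $\mathcal F'$. Their union is $\overline G\times\mathbb R$, and both contain the origin. On $\overline G$ define
$$\overline u(\xi)=\max\{z:(\xi,z)\in\mathcal F\},\qquad\underline u(\xi)=\min\{z:(\xi,z)\in\mathcal F'\}.$$
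Then $\underline u\le\overline u$, and both are bounded in modulus by $C(1+|\xi|)^{1+\alpha}$. The function $\underline u$ is lower semicontinuous and $\overline u$ is upper semicontinuous.

For continuous $\psi$ and all large $k$, the definitions and (6) give the following facts, together with their symmetric versions.

- **(P1)** If $Z$ is compact and $\psi<\underline u$ on $Z\cap\overline G$, then $E'\cap\{\xi\in Z,\ -1<z<\varepsilon\psi(\xi)\}$ is null.
- **(P2)** If $\psi(\xi_0)>\underline u(\xi_0)$ and $r>0$, then $E'\cap\{\xi\in D_r(\xi_0),\ -1<z<\varepsilon\psi(\xi)\}$ has positive measure.

We will show that $\underline u=\overline u$, and that this function is linear and independent of $t$ in cases (I) and (III), and linear in case (II).

### Step 2. The calibration inequality

Let $\psi$ be a constant plus a function in $C_c^\infty(\mathbb R^m)$, and put $\phi(x)=z-\varepsilon\psi(\xi)$. For $x\in\Omega$ define
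$$h(x)=\text{p.v.}\int_\Omega\operatorname{sgn}(\phi(y)-\phi(x))K(x-y)\,dy+\sigma\int_{\Omega^c}K(x-y)\,dy .$$
We first expand $h$. With $p=\nabla\phi(x)$, put
$$T(x)=\int_\Omega\big(\operatorname{sgn}(\phi(y)-\phi(x))-\operatorname{sgn}(p\cdot(y-x))\big)K(x-y)\,dy,$$
$$R_\psi(\xi,\eta)=\psi(\eta)-\psi(\xi)-\nabla\psi(\xi)\cdot(\eta-\xi).$$
On the vertical line over $\eta\in\mathbb R^m$, the difference of signs equals $-2\operatorname{sgn}R_\psi$ on a segment of length $\varepsilon|R_\psi|$ and vanishes elsewhere. Heights on this segment differ from $z$ by at most $C\varepsilon|\eta-\xi|$. So on the segment
$$(1-C\varepsilon^2)K(\xi-\eta)\le K(x-y)\le K(\xi-\eta).\tag8$$
In particular,
$$|T(x)|\le2\varepsilon\int_{\mathbb R^m}|R_\psi(\xi,\eta)|K(\xi-\eta)\,d\eta\le\frac{C_\psi\,\varepsilon}{1-s}.\tag9$$

Let $x$ range over a bounded set. In $h-T$, replace $\Omega$ by $\{y_n>f(x')\}$. On the symmetric difference of these sets, $3|x-y|\ge d(x)+|x'-y'|$. So the error is at most
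$$C\delta\varepsilon\int_0^\infty\frac{r(1+r^\alpha)\,r^{n-2}}{(d+r)^{n+s}}\,dr\le C\delta\varepsilon(1+d^{-s}).$$
By (2), what remains is $d^{-s}Y(p)$. In cases (I) and (III), the angle between $p$ and $e_n$ is $\theta+\varepsilon\partial_t\psi+O(\varepsilon^2)$. Hence (3) gives
$$h=T-2\mu\varepsilon\Big(\frac{\sin\theta}{d}\Big)^s\partial_t\psi+o(\varepsilon)(1+d^{-s}).\tag{10}$$
In case (II), $d^{-s}|Y(p)|\le C\varepsilon d_0^{\alpha-s}=o(\varepsilon)$, so (10) holds without the middle term.

Let $D=D_{2r}(\xi_0)$. Call $(\psi,D)$ a *test pair* if $\psi<\underline u$ on $(\overline G\cap\overline D)\setminus D_r(\xi_0)$. Put
$$Q=D\times(-1,1),\qquad A^\lambda=E'\cap Q\cap\{\phi<-\lambda\}\quad(\lambda\ge0).$$
By (P1) and (6), $A^0\subset D_r(\xi_0)\times(-C\varepsilon,C\varepsilon)$ for large $k$. We claim that each $A=A^\lambda$ satisfies
$$\mathcal N(A)+\int_A\tau\le\int_A(h+\Lambda),\tag{11}$$
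where $\Lambda=o(\varepsilon)$ is the minimality constant and
$$\mathcal N(A)=2\int_A\int_{E\cap Q}1_{\{\phi(y)>\phi(x)\}}K(x-y)\,dy\,dx,$$
$$\tau(x)=\int_{\Omega\setminus Q}\big(\operatorname{sgn}(\phi(y)-\phi(x))+1_E(y)-1_{E'}(y)\big)K(x-y)\,dy .$$

Indeed, $P(A)<\infty$ by Lemma 1, and comparison with $E\cup A$ gives
$$-\Lambda|A|\le I(A,E'\setminus A)-I(A,E)+\sigma I(A,\Omega^c).$$
For each $k$, the truncated integrals defining $h$ are bounded by a multiple of $1+d^{-s}$, which is integrable on $A$. The contribution of $A\times A$ cancels by antisymmetry. Therefore
$$\int_Ah=\int_A\int_{\Omega\setminus A}\operatorname{sgn}(\phi(y)-\phi(x))K(x-y)\,dy\,dx+\sigma I(A,\Omega^c).$$
Subtract the two relations. Points $y\in(E'\cap Q)\setminus A$ contribute nothing, since $\phi(y)\ge-\lambda>\phi(x)$. This proves (11).

By (6) and (7), $|\tau|\le C\varepsilon$ on $A^0$, with $C$ depending on the test pair.

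### Step 3. Small bumps

Fix $b\in C_c^\infty(D_2)$ with $0\le b\le4$, $b(0)=3$, $b<1$ outside $D_1$, and $\partial_mb>0$ on $\overline D_1\cap\{\xi_m=0\}$. A suitable radial bump centred at a small positive multiple of $e_m$ has these properties. For $\xi_0\in\overline G$ and $\kappa>0$, take
$$\psi(\xi)=\underline u(\xi_0)+\kappa\Big(b\Big(\frac{\xi-\xi_0}r\Big)-2\Big).$$

**Claim.** There is $\bar r(\xi_0,\kappa)>0$ such that for $r<\bar r$, $(\psi,D_{2r}(\xi_0))$ is a test pair. For large $k$,
$$A^0\subset\{\xi\in D_r(\xi_0),\ |z/\varepsilon-\underline u(\xi_0)|<2\kappa\},\qquad|A^{\varepsilon\kappa/2}|>0,\tag{12}$$
$$(1-s)\mathcal N(A^\lambda)\le C_0\,\varepsilon\kappa r^{-1-s}|A^\lambda|\qquad\text{for all }\lambda\ge0.\tag{13}$$
The constant $C_0$ is independent of $\xi_0,\kappa,r,\lambda$.

*Proof.* Choose $\rho\in(0,1)$ with $\underline u>\underline u(\xi_0)-\kappa$ on $\overline G\cap\overline D_\rho(\xi_0)$, and let $r<\rho/2$. Then $\psi<\underline u$ on this set outside $D_r(\xi_0)$. So we have a test pair, and (12) follows from (P1) and (P2).

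For $x\in A^0$, the integrand of $\tau(x)$ can be negative only on $(E'\cap\{\phi<0\})\setminus Q$. By (P1), this set lies outside $D_\rho(\xi_0)\times(-1,1)$. By (6) and (7), $\tau\ge-C(\xi_0,\kappa,\rho)\varepsilon$. This is at least $-\varepsilon\kappa r^{-1-s}$ for small $r$.

By (9) and scaling, $(1-s)|T|\le C\varepsilon\kappa r^{-1-s}$. The other terms in (10) are at most $C\varepsilon\kappa r^{-1-s}$ where $d\ge cr$. If $\xi_0\in G$ and $r$ is small, this covers all of $A^0$. If $\xi_0\in\partial G$ and $c$ is small, then $\partial_t\psi\ge c'\kappa/r$ on $A^0\cap\{d<cr\}$. There the sum of those terms is negative for large $k$. Now (11) gives (13). ∎

We decrease $\bar r$ so that the symmetric claim, for $\overline u$ and $E$, also holds.

### Step 4. Continuity in cases (I) and (II)

Suppose $\omega=\overline u(\xi_0)-\underline u(\xi_0)>0$. Take $\kappa<\omega/6$ and $r<\bar r(\xi_0,\kappa)$. For large $k$, the set
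$$\Omega\cap\{\xi\in D_r(\xi_0),\ \underline u(\xi_0)+\omega/3<z/\varepsilon<\overline u(\xi_0)-\omega/3\}$$
has measure at least $c\varepsilon\omega r^m$. By symmetry we may assume that $E$ fills at least half of it. Since $\phi>0$ on this set,
$$\mathcal N(A^0)\ge c\,\varepsilon\omega r^{-1-s}|A^0|.$$
By (12) and (13), $(1-s)\omega\le C\kappa$. This is false for small $\kappa$.

Thus $u:=\underline u=\overline u$ is continuous on $\overline G$.

### Step 5. The limit equation in cases (I) and (II)

Let $(\psi,D)$ be any test pair. Put $w=\psi-u$, $D^+=D\cap G$ and $v=w_+1_{D^+}$. Use the variables $(\xi,a)$ with $a=-\phi/\varepsilon$. By (P1), the set $E$ converges to $\{\xi\in G,\ a>w(\xi)\}$, and $A^0$ converges to $\{0<a<v(\xi)\}$.

At a fixed point $(\xi,a)$ with $\xi\in G\cap D_r(\xi_0)$, formulas (7)–(10) give
$$\frac\tau{2\varepsilon}\to\int_{G\setminus D}(a-w(\eta))K(\xi-\eta)\,d\eta,$$
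$$-\frac h{2\varepsilon}\to\int_GR_\psi(\xi,\eta) K(\xi-\eta)\,d\eta+\mu t^{-s}\partial_t\psi(\xi).$$
The last term is absent in case (II). Since $\int_{\{\eta_m>t\}}\eta_mK(\eta)\,d\eta=\mu t^{-s}$, the second limit equals
$$L\psi(\xi):=\text{p.v.}\int_G(\psi(\eta)-\psi(\xi))K(\xi-\eta)\,d\eta .$$

On $A^0$, the function $\tau/\varepsilon$ is bounded and $|h|/\varepsilon\le C(1+d^{-s})$. The latter bound is equi-integrable in $(\xi,a)$, because $s<1$ and, in case (I), $\partial_td\ge\frac12\sin\theta$. Divide (11) by $2\varepsilon^2$ and apply Fatou's lemma to $\mathcal N$. We obtain
$$\iint_{D^+\times D^+}K(\xi-\eta)\int_0^{v(\xi)}(a-w(\eta))_+\,da+\iint_{D^+\times(G\setminus D)}K(\xi-\eta)\int_0^{v(\xi)}(a-w(\eta))\,da\le-\int_Gv\,L\psi .$$
Computing the inner integrals and symmetrizing in $\xi,\eta$ turns this into
$$\frac12\iint_{G\times G}\Big([v][w]-\frac12[v]^2\Big)K(\xi-\eta)\le-\int_Gv\,L\psi .\tag{14}$$

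On $D^+\times D^+$ we have $[v][w]\ge[v]^2$. The rest of the integral converges absolutely, since $v$ vanishes outside $D_r(\xi_0)$ and $\alpha<s$. Hence $v\in H^{(1+s)/2}(G)$. We can choose test pairs with $\psi>u$ on any given bounded subset of $\overline G$. Therefore $u\in H^{(1+s)/2}_{\rm loc}(\overline G)$.

The right side of (14) equals $\mathcal B(\psi,v)$, so (14) becomes
$$\mathcal B(u,v)+\tfrac12\mathcal B(v,v)\ge0.\tag{15}$$

Let $0\le\zeta\in C_c^\infty(D_r(\xi_0))$ and $\lambda>0$. By reflection and mollification, choose $u_j\in C_c^\infty(\mathbb R^m)$ converging to $u$ uniformly on $D^+$ and in $H^{(1+s)/2}(D^+)$. Choose $c_j\to0$ with $c_j>\sup_{D^+}|u_j-u|$.

Then $(u_j+\lambda\zeta-c_j,D)$ is a test pair. The corresponding functions $v_j$ converge to $\lambda\zeta$ in $H^{(1+s)/2}(G)$, since taking the positive part is continuous in this norm. In (15), let $j\to\infty$, divide by $\lambda$, and let $\lambda\to0$. This gives $\mathcal B(u,\zeta)\ge0$.

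By symmetry, $\mathcal B(u,\zeta)=0$. The ball was arbitrary, so this holds for all $\zeta\in C_c^\infty(\mathbb R^m)$. By (F3), $u$ is affine, and it is independent of $t$ in case (I).

### Step 6. Viscosity inequalities in case (III)

Suppose $\underline u-\psi$ has a strict local minimum, equal to $0$, at $\xi_0\in\overline G$. We show that neither of the following can occur:

(i) $\xi_0\in G$ and $\Delta\psi(\xi_0)>0$;

(ii) $\xi_0\in\partial G$ and $\partial_t\psi(\xi_0)>0$.

It suffices to prove that, for small $r$ and large $k$,
$$(1-s)h\le-c\varepsilon\quad\text{at points of $H$ with }\xi\in D_r(\xi_0),\ z=O(\varepsilon).\tag{16}$$
Indeed, for small $c'>0$, $(\psi+c',D_{2r}(\xi_0))$ is a test pair with $|A^0|>0$. Since $|\tau|\le C\varepsilon$, (16) contradicts (11) as $s\to1$.

The region $|\eta-\xi|>r$ contributes $O(\varepsilon)$ to $T$. Also, $(1-s)\int_{D_r}|\eta|^2K(\eta)\,d\eta$ tends to a positive dimensional constant. In situation (i), (8), (10) and Taylor's formula therefore give $(1-s)h/\varepsilon\to-c(n)\Delta\psi(\xi)$ uniformly. This proves (16).

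In situation (ii), let $|R_\psi|\le C_1|\eta-\xi|^2$. Near $\xi_0$, replace $\psi$ by $\psi-\frac12\partial_t\psi(\xi_0)\,t+C_2t^2$. This preserves (ii) and the strict local minimum. The new remainder is at least
$$C_2(\eta_m-\xi_m)^2-C_1|\eta-\xi|^2 .$$
On the cone $\eta_m-\xi_m\ge|\eta-\xi|/2$, the vertical segments of Step 2 lie entirely in $H$. Hence
$$\limsup\,(1-s)T/\varepsilon\le CC_1-cC_2,$$
which is negative for large $C_2$. The remaining terms of (10) have negative sum because $\partial_t\psi>0$. So (16) holds again.

Extend $\underline u$ evenly in $t$. For $\lambda>0$, no smooth $\psi$ touches $\underline u-\lambda|t|$ from below at a point with $t=0$. Otherwise one of the functions $\psi(\cdot,\pm t)+\lambda t$ would give situation (ii). By (i), $\underline u-\lambda|t|$ is then superharmonic in $\mathbb R^m$. Letting $\lambda\to0$, so is $\underline u$. By symmetry, the even extension of $\overline u$ is subharmonic.

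### Step 7. Continuity in case (III)

Step 4 degenerates as $s\to1$, so we argue differently. Let $B_\ell^+$ be the half of $B_\ell$ with positive vertical coordinate. If $g\ge0$ and $g(2y)\le2g(y)$, then
$$\int_{B_\ell^+}g\le2(1-s)\,\ell^{n+s}\int_{B_\ell^+}gK .\tag{17}$$
This is an argument from [BBM]. Let $a_j$ be the integral of $gK$ over $B^+_{2^{-j}\ell}\setminus B^+_{2^{-j-1}\ell}$. Then $a_{j+1}\ge2^{s-1}a_j$, so $a_j\le(1-s)\sum_ia_i$. Multiplying by $(2^{-j}\ell)^{n+s}$ and summing gives (17).

*A lower bound for volumes.* Take $\xi_0\in G$ and the bump of Step 3, with $r<\bar r$ and $\overline D_{2r}(\xi_0)\subset G$. We show by a De Giorgi iteration that, for large $k$,
$$|A^0|\ge c\,\varepsilon\kappa r^m,\tag{18}$$
with $c$ independent of $\xi_0,\kappa,r$.

Work in the coordinates $(\xi,\phi)$. They preserve volume and, for large $k$, distort distances by a factor of at most $2$. Put
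$$V(\lambda)=|A^\lambda|,\qquad\Theta=\varepsilon\kappa r^{-1-s},\qquad X=A^\lambda\cup\{\phi\ge-\lambda\},\qquad g(y)=|\{x\in X:x+y\notin X\}|.$$
Then $g(2y)\le2g(y)$. If $y\in B_r^+$, $x\in X$ and $x+y\notin X$, then $\phi(x)<\phi(x+y)<-\lambda$. It follows that $x\in A^\lambda$ and $x+y\in E\cap Q$. So (13) and (17) give
$$\int_{B_\ell^+}g\le C\Theta\ell^{n+s}V(\lambda)\qquad(\ell\le r).$$

Let $0<a\le\ell/2$. If $x\in A^{\lambda+a}$ and $y\in D_{\ell/2}\times(0,a)$, then $x+y\notin X$ unless $x+y\in A^\lambda$. Therefore
$$V(\lambda+a)\big(c\,\ell^ma-V(\lambda)\big)\le C\Theta\ell^{n+s}V(\lambda).$$
Take $a=C_3\Theta\ell^{1+s}$ with $C_3$ large. This is at most $\ell/2$ for large $k$. We obtain
$$V(\lambda)\le\Theta\ell^{n+s}\quad\Longrightarrow\quad V(\lambda+C_3\Theta\ell^{1+s})\le\Theta(\ell/2)^{n+s}.$$
If $V(0)\le\Theta\ell^{n+s}$ for $\ell=r/(4C_3)$, iteration gives $V(\varepsilon\kappa/2)=0$. This contradicts (12), so (18) holds.

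*Equality almost everywhere.* Fix a ball $D_*$ whose concentric dilate $8D_*$ lies in $G$. Take a test pair $(\psi,4D_*)$ such that, on $\overline D_*$, $\psi$ is a constant larger than $\overline u$. By (9)–(11), $(1-s)\mathcal N(A^0)\le C\varepsilon^2$.

Return to the coordinates $(\xi,z)$. Let $Q_*=D_*\times(-c,c)\subset H$, and now put
$$g(y)=|\{x\in E'\cap Q_*:x+y\in E\cap Q_*\}|.$$
By convexity of $Q_*$, $g(2y)\le2g(y)$. For $y\in B_\ell^+$, the points $x$ counted here lie in $A^0$ by the symmetric version of (P1), and they satisfy $\phi(x+y)>\phi(x)$. Hence (17) gives
$$\int_{B_\ell^+}g\le C\varepsilon^2\ell^{n+s}.\tag{19}$$

For $\kappa,\rho>0$, let $S$ be the set of $\xi\in\frac12D_*$ with $\overline u(\xi)-\underline u(\xi)>4\kappa$ and $\bar r(\xi,\kappa)>\rho$. For small $r<\rho$, take a maximal $2r$-separated subset $\xi_1,\dots,\xi_J$ of $S$.

Apply (12), (18) and their symmetric versions. For large $k$, over each $D_r(\xi_i)$ a subset of $E'$ lies below a subset of $E$. Both have volume at least $c\varepsilon\kappa r^m$ and heights $O(\varepsilon)$. So (19) with $\ell=3r$ gives
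$$J\kappa^2r^{2m}\le Cr^{m+1}.$$
The outer measure of $S$ is thus at most $CJr^m\le Cr/\kappa^2$. Letting $r\to0$ shows that $S$ is null.

Taking countably many $\kappa,\rho,D_*$, we get $\overline u=\underline u$ almost everywhere. By Step 6, $\overline u-\underline u\ge0$ is subharmonic, so it vanishes everywhere. The common function $u$ is harmonic, even in $t$, and of subquadratic growth. It is therefore affine and independent of $t$.

### Step 8. Conclusion

In all cases $u(0)=0$, so $u(\xi)=q\cdot\xi$. In cases (I) and (III), $q$ is orthogonal to both $\nu$ and $e_n$. So in every case there is a unit vector $\nu'=\nu-\varepsilon q+O(\varepsilon^2)$ that is admissible at scale $1/2$. By (P1) and its symmetric version, (4) holds for $\nu'$ with $r=1/2$ and $b=o(\varepsilon)$. This contradicts $\beta(1/2)>\varepsilon/2$ and proves Proposition 3. ∎

## 4. Proof of Theorem C

Let $\delta$ be given by Proposition 3(a), and put $r_i=2^{-i-3}\delta^{1/\alpha}$.

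Fix $x\in M\cap B_{1/2}$. Use coordinates centred at $x$ in which $e_n$ is the inner normal at a nearest point of $\partial\Omega$. Then $\Omega$ is a graph domain with function $f_x$, where $\nabla f_x(0)=0$ and $|\nabla f_x|\le C\varepsilon_0$. Let $\beta_x$ be the flatness in these coordinates.

Let $\nu$ be the normal of $W$. By Lemma 1, in $\Omega\cap B_{3/4}$ the set $E$ agrees with the half-space defining $W$ outside a slab of width $C\varepsilon_0^{1/n}$. Moreover $\nu$ is within $C\varepsilon_0$ of a vector admissible at all scales. Hence, for small $\varepsilon_0$,
$$\beta_x(2^jr_0)\le\delta2^{j\alpha}\qquad(j\ge0).$$
Here the slab bound handles the scales $2^jr_0<1/8$, and at larger scales the right side is at least $1$.

Put
$$\gamma_i=\varepsilon_0r_i^s+\sup_{y'}\frac{|\nabla f_x(r_iy')|}{(1+|y'|)^\alpha},\qquad b_0=\delta,\qquad b_{i+1}=\max\{2^{-\alpha}b_i,\ \gamma_{i+1}/\delta\}.$$
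For small $\varepsilon_0$ we have $\gamma_i\le\delta^2$. So $b_i\le\delta$ and $\gamma_i\le\delta b_i$. Apply Proposition 3(a) successively at the scales $r_i$, with $\varepsilon=b_i$. By induction,
$$\beta_x(2^jr_i)\le b_i2^{j\alpha}\qquad(i,j\ge0).$$
Since $f_x\in C^1$, we have $\gamma_i\to0$, and so $b_i\to0$. At a contact point every admissible normal makes the Young angle. Thus all blow-ups there are Young wedges.

Now let $f\in C^{1,\alpha}$. Then $\gamma_i\le Cr_i^\alpha$, and so $b_i\le Cr_i^\alpha$, uniformly in $x$. By (5), the optimal normals at the scales $r_i$ converge at rate $r_i^\alpha$ to a unit vector $\nu(x)$. It satisfies (1) if $x\in\partial\Omega$. Using (4) and (5) at a scale comparable to $|x-y|$, we get
$$|(y-x)\cdot\nu(x)|\le C|x-y|^{1+\alpha},\qquad|\nu(x)-\nu(y)|\le C|x-y|^\alpha\qquad(x,y\in M\cap B_{1/2}).$$
By Whitney's extension theorem, there is $\Phi\in C^{1,\alpha}(\mathbb R^n)$ with $\Phi=0$ and $\nabla\Phi=\nu$ on $M\cap B_{1/2}$.

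Near $x\in M\cap B_{1/2}$, the set $\{\Phi=0\}$ is a $C^{1,\alpha}$ hypersurface. If $x\in\partial\Omega$, it is transversal to $\partial\Omega$ by (1). So $x$ has a small neighbourhood $O$ in which the two sets $O\cap\Omega\cap\{\pm\Phi>0\}$ are connected.

These sets miss $M$, so $1_E$ is almost everywhere constant on each. The two constants differ because $x\in M$. Hence $M\cap O=\{\Phi=0\}\cap\overline\Omega\cap O$, and by (4) the outer normal of $E$ is $\nu$. ∎

## 5. Proof of Theorem A

Let $\Sigma=\Sigma(E)$ be the set of contact points at which no blow-up is a Young wedge. At any other contact point, Theorem C applies after localization and rescaling. If $\partial\Omega$ is only $C^1$, we use it with $\alpha=s/2$. This shows that $\Sigma$ is relatively closed and proves assertions 1 and 2.

Singular points persist in blow-up limits. Indeed, let $E_k\to E_\infty$ be a blow-up sequence, and let $x_k\in\Sigma(E_k)$ converge to $x$. By Lemma 2, $x$ is a contact point of $E_\infty$. If $x\notin\Sigma(E_\infty)$, then Theorem C applies to $(E_k-x_k)/r$ for some fixed small $r$ and all large $k$. This contradicts $x_k\in\Sigma(E_k)$.

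Assertion 3 now follows from (F2) and the next lemma with $N=2$.

**Lemma 4.** Let $2\le N\le n$. Suppose every minimizing cone in the half-space of $\mathbb R^N$ is empty, the whole half-space, or a Young wedge. Then $\mathcal H^q(\Sigma)=0$ for all $q\ge0$ with $q>n-N-1$.

*Proof.* We use Federer's reduction, as in [M, Chapter 28]. Suppose $\mathcal H^q(\Sigma)>0$. Blow up at a point where $\Sigma$ has positive upper $\mathcal H^q_\infty$-density. Singular points persist, and $\mathcal H^q_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets. So we obtain a global minimizer in $H$ with $\mathcal H^q(\Sigma)>0$. By (F2), a second such blow-up is a cone with the same property.

Suppose this cone is invariant along a $j$-dimensional subspace of $\partial H$, with $j<q$. Blowing up at a density point outside the subspace produces a cone with one more invariant direction, and still $\mathcal H^q(\Sigma)>0$. We eventually reach $j\ge q$, and hence $j\ge n-N$. The cone is then $\mathbb R^{n-N}\times\mathcal C$.

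The cone $\mathcal C$ is minimizing. To see this, remove one factor $\mathbb R$ at a time. Integrating $K$ in one variable gives a multiple of the kernel in one dimension less. Suppose a competitor lowers the energy of the cross-section by $a>0$, and use it in the slab $|x_1|<R$. The energy of the cylinder then changes by at most $-caR+CR^{1-s}$, where the error bounds the interactions across $|x_1|=R$. This is negative for large $R$, which is impossible.

By hypothesis $\mathcal C$ is trivial or a Young wedge. Since $\theta$ does not depend on the dimension, $\mathbb R^{n-N}\times\mathcal C$ has no singular points. This is a contradiction. ∎

## 6. Proof of Theorem B

We use two more published results.

**(F4)** For a bounded Lipschitz open set $O$, put $J_s(F;O)=(1-s)I(F\cap O,O\setminus F)$. If $F$ has finite perimeter in $O$, then $J_s(F;O)\to c_n\operatorname{Per}(F;O)$ as $s\to1$ [D]. If $s_k\to1$ and $J_{s_k}(E_k;B_R)$ is bounded for each $R$, then a subsequence converges in $L^1_{\rm loc}$ to a set $E$, and $c_n\operatorname{Per}(E;O)\le\liminf J_{s_k}(E_k;O)$ [ADM].

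**(F5)** Consider the classical capillarity energy of sets $F\subset H$,
$$\mathcal P(F;B)=\operatorname{Per}(F;B\cap H)+\sigma\operatorname{Per}(F;B\cap\partial H).$$
Its minimizers have no singular contact points if $n\le4$, or if $n\le7$ and $|\sigma|<\sigma_0$ [CEL, Theorems 1.1 and 1.2]. In these cases a nontrivial minimizing cone is therefore a wedge of angle $\arccos(-\sigma)=\theta(1,\sigma)$.

By Lemma 4, it suffices to prove assertion 1. By symmetry, assume $\sigma\ge0$. Suppose that $n\le N$, that $s_k\to1$, and that $E_k$ are nontrivial minimizing cones which are not Young wedges. By Lemma 1 and (F4), a subsequence converges to a cone $E$ of locally finite perimeter, different from $\emptyset$ and $H$.

We claim that $E$ minimizes $\mathcal P$. For functions on $\mathbb R^n$ write $[v]=v(x)-v(y)$, and put
$$\mathcal K(x,y)=\big(\sigma+(1-\sigma)1_{H\times H}(x,y)\big)K(x-y)\ge0 .$$
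The fractional capillarity energy of $F\subset H$ is $\frac12\iint|[1_F]|\,\mathcal K$, with the corresponding localization to balls.

Let $F\subset H$ have locally finite perimeter, with $F\Delta E\Subset B_R$. For $R'>R$, take $\chi\in C_c^\infty(B_{R'};[0,1])$ equal to $1$ on $B_R$. Put $v=\chi1_F+(1-\chi)1_{E_k}$. Then
$$|[v]|\le\chi(x)|[1_F]|+(1-\chi(x))|[1_{E_k}]|+|[\chi]|\,1_{F\Delta E_k}(y).$$
Each set $\{v>a\}$, $0<a<1$, is a competitor for $E_k$. Integrating the minimality inequality in $a$ gives
$$\iint\chi(x)|[1_{E_k}]|\,\mathcal K\le\iint\chi(x)|[1_F]|\,\mathcal K+\iint|[\chi]|\,1_{F\Delta E_k}(y)K(x-y).$$

Multiply by $1-s_k$. The function $(1-s_k)\int|[\chi]|K(x-y)\,dx$ is bounded by $C(1+|y|)^{-n-1/2}$ and tends to zero for $y\in B_R$. Outside $B_R$, $1_{F\Delta E_k}\to0$ in $L^1_{\rm loc}$. So the last term vanishes in the limit. In the middle term, points $y\notin B_{R'}$ contribute $O(1-s_k)$.

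Now (F4), applied to balls and half-balls, gives $\mathcal P(E;B_R)\le\mathcal P(F;B_{R'})$. Since $E$ is a cone, $\operatorname{Per}(F;\partial B_R)=\operatorname{Per}(E;\partial B_R)=0$. Letting $R'\downarrow R$ proves the claim.

By (F5), $E$ is a wedge of angle $\theta(1,\sigma)=\lim\theta(s_k,\sigma)$. The uniform density estimates of Lemma 1 then give $\varepsilon_k:=\beta_{E_k}(1)\to0$. Since $E_k$ is a cone but not a Young wedge, $\beta_{E_k}(r)=\varepsilon_k>0$ for every $r$. For large $k$, Proposition 3(b) gives $\varepsilon_k\le\varepsilon_k/2$, a contradiction. ∎
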